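\documentclass[12pt]{amsart}
\usepackage[textwidth=430pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\O{\mathcal O}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\DD{\mathbb D}
\newcommand\MM{\mathbb M}
\newcommand\FF{\mathbb F}
\newcommand\TT{\mathbb T}
\newcommand\KK{\mathbb K}
\newcommand\F{\mathcal F}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\fM{\mathfrak M}
\newcommand\fT{\mathfrak T}
\newcommand\bZ{\mathbf Z}
\newcommand\sZ{\mathsf Z}
\newcommand\sL{\mathsf L}
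\newcommand\sfc{\mathsf c}
\newcommand\pt{\mathsf p}
\newcommand\DT{\mathrm{DT}}
\newcommand\PT{\mathrm{PT}}
\newcommand\vir{\mathrm{vir}}
\newcommand\fl{\mathrm{fl}}
\newcommand\rel{\mathrm{rel}}
\newcommand\ext{\mathcal Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}
\title[Higher rank wall-crossing with descendents]{Higher rank wall-crossing and the descendent DT/PT correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare virtual counts of slope stable sheaves and of PT stable objects, of any rank $r$, on a smooth projective 3-fold $X$. We assume only that the sheaf counts are defined; $X$ need not be Calabi-Yau, Fano, or toric. We prove a closed wall-crossing formula for all descendent integrals, in which the MacMahon function appears as a multiplicative characteristic class of the universal object.

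The formula extends Y.~Toda's higher rank DT/PT correspondence beyond Calabi-Yau 3-folds and gives a virtual counterpart of the Euler characteristic formulas of A.~Gholampour and M.~Kool. In rank 1 it reduces the conjecture of Oblomkov-Okounkov-Pandharipande on DT descendent series to rationality for stable pairs, and so proves it for Fano 3-folds. The proof uses flags and Higgs fields, together with a non-holomorphic vector field that makes up for the non-compactness of the resulting moduli spaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth connected projective 3-fold over $\C$ with canonical bundle $K$, and let $M(q)=\prod_{k>0}(1-q^k)^{-k}$. For a torsion free sheaf $\F$ of rank $r$ and homological dimension $\leq 1$, A.~Gholampour and M.~Kool proved
\begin{equation}\label{GKeq}
\sum_n e\big(\Quot(\F,n)\big)\,q^n=M(q)^{r e(X)}\sum_n e\big(\Quot(\ext^1(\F,\O_X),n)\big)\,q^n ,
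\end{equation}
first for reflexive sheaves of rank 2 \cite{GK1} and then in general \cite{GK2}. This is the wall-crossing between sheaves and Pandharipande-Thomas (PT) objects, seen through Euler characteristics. The deformation invariant counts are instead integrals over virtual classes \cite{Tho,GKY}, and Hall algebra arguments reach these only when $X$ is Calabi-Yau. We determine how the virtual integrals change on an arbitrary $X$.

Fix a polarization $H$, a rank $r\geq 1$, a line bundle $L$, and $\beta\in H^4(X)$.\footnote{Cohomology has rational coefficients. Every object with fixed determinant has the $r$th roots of unity as automorphisms, and we always divide these out. The universal object then becomes twisted, which affects neither its Chern character nor the flag bundles used below.} Let $\fM_n$ be the stack of objects $E\in D^b(X)$, with an isomorphism $\det E\cong L$, such that
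\begin{itemize}
\item $\cH^0(E)$ is a $\mu_H$-stable torsion free sheaf of rank $r$, $\cH^1(E)$ has finite length, and all other cohomology sheaves vanish,
\item $\ch_2(E)=\beta$ and $\chi(E)=r\chi(\O_X)-n$.
\end{itemize}
It is empty for $n\ll0$. It contains two open substacks
$$
\DT_n=\{\cH^1(E)=0\},\qquad \PT_n=\{\Hom(\O_x[-1],E)=0\ \text{for all } x\in X\}.
$$
The first is the moduli space of stable sheaves. The second is J.~Lo's moduli space of PT stable objects \cite{Lo,Tod}, which for $r=1$ and $L=\O_X$ are the stable pairs of \cite{PT}. We make the usual assumptions under which $\DT_n$ is projective and has a virtual class:
\begin{itemize}
\item[(A1)] there are no strictly $\mu_H$-semistable sheaves with invariants $r,L,\beta$,
\item[(A2)] $\Ext^3(\F,\F)_0=0$ for all $\F\in\DT_n$ and all $n$.
\end{itemize}
Both are automatic for $r=1$. In any rank, (A1) holds if $\gcd(r,c_1(L)H^2)=1$, and (A2) holds if $K\cdot H^2<0$ or $H^0(K^{-1})\neq0$. They imply that $\PT_n$ is also proper with a virtual class (Lemma \ref{ends}).

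Let $\DD$ be the free graded-commutative algebra on symbols $\ch_i(\gamma)$, linear in $\gamma\in H^*(X)$. On $\fM_n$ we realize $\ch_i(\gamma)$ as $\int_X\ch_i(\mathbb E)\,\gamma$, where $\mathbb E$ is the universal object. For $\tau\in\DD$ put
$$
\sZ_{\DT}(\tau)=\sum_n q^n\int_{[\DT_n]^{\vir}}\tau,\qquad
\sZ_{\PT}(\tau)=\sum_n q^n\int_{[\PT_n]^{\vir}}\tau .
$$
The Calabi-Yau case is due to T.~Bridgeland for $r=1$ \cite{Bri} and to Y.~Toda in general \cite{Tod}.

\begin{theorem}[Bridgeland, Toda]\label{toda}
If $K\cong\O_X$, $H^1(\O_X)=0$, and $\gcd(r,c_1(L)H^2)=1$, then
$\sZ_{\DT}(1)=M((-1)^rq)^{re(X)}\,\sZ_{\PT}(1)$.
\end{theorem}

To state our result, let $\DD^+\subset\DD$ be generated by the $\ch_i(\gamma)$ with $\gamma\in H^{>0}(X)$. The classes $\ch_i(1)$ vanish for $i<3$, and we collect the others using formal variables $u_i$:
$$
\mathsf U=\sum_{i\geq0}u_i\,\ch_{i+3}(1),\qquad u(z)=\sum_{i\geq0}u_i\frac{z^i}{i!}.
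$$
Let $\pt\in H^6(X)$ be the class of a point. Define a $\DD$-linear map $\langle\cdot\rangle:\DD[z]\to\DD$ by $\langle z^j\rangle=j!\,\ch_j(\pt)$, and set $\prod_xf(x):=\exp\langle\log f(z)\rangle$. This is the product over the Chern roots $x$ of the restriction of $\mathbb E$ to a point of $X$. Finally let
$$
\sfc=\int_Xc_3(T_X\otimes K)=\int_X (c_3-c_1c_2).
$$

\begin{theorem}\label{main}
Let $X$ be any smooth projective 3-fold and assume \textup{(A1), (A2)}. Then for all $\tau\in\DD^+$
\begin{equation}\label{maineq}
\sZ_{\DT}\big(\tau\,e^{\mathsf U}\big)=\sZ_{\PT}\Big(\tau\,e^{\mathsf U}\prod_xM\big((-1)^rq\,e^{-u(x)}\big)^{\sfc}\Big).
\end{equation}
\end{theorem}

Taking coefficients in the $u_i$ expresses every DT descendent series in terms of PT series. At $u=0$ we obtain the extension of Theorem \ref{toda}.

\begin{corollary}\label{stationary}
For $\tau\in\DD^+$ we have $\sZ_{\DT}(\tau)=M((-1)^rq)^{r\sfc}\,\sZ_{\PT}(\tau)$.
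\end{corollary}

Descendents of 1 bring in the series $F_3(q)=q\frac{d}{dq}\log M(q)=\sum_{k>0}k^2q^k/(1-q^k)$. For example, for $\tau\in\DD^+$,
$$
\frac{\sZ_{\DT}(\tau\ch_{i+3}(1))}{M((-1)^rq)^{r\sfc}}=\sZ_{\PT}\big(\tau\ch_{i+3}(1)\big)-\sfc\,F_3((-1)^rq)\,\sZ_{\PT}\big(\tau\ch_i(\pt)\big).
$$

\begin{corollary}\label{F3}
Let $\tau\in\DD$ be a monomial containing $m$ descendents of $1$. Then $\sZ_{\DT}(\tau)/M((-1)^rq)^{r\sfc}$ is a polynomial in the series $(q\frac{d}{dq})^jF_3((-1)^rq)$, $0\leq j<m$, whose coefficients are PT descendent series. For $r=1$ and $X$ Fano or toric, these coefficients are rational functions of $q$.
\end{corollary}

When $\F$ is reflexive, the right-hand side of \eqref{GKeq} is a power of $M(q)$ times a polynomial. The same structure holds for the virtual counts.

\begin{corollary}\label{laurent}
Suppose $\F^{**}/\F$ has finite length for all $\F\in\DT_n$ and all $n$, as happens when $c_2\cdot H$ is minimal. Then for $\tau\in\DD^+$, the series $\sZ_{\DT}(\tau)$ is $M((-1)^rq)^{r\sfc}$ times a Laurent polynomial.
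\end{corollary}

\begin{remark}[Earlier work]
In rank 1, the DT/PT correspondence was conjectured in \cite{PT}. For descendents of classes of degree $\geq2$ it is the absolute case of a conjecture in \cite[Conj.~5.4.2]{MR}, and it is proved for toric 3-folds in \cite{OOP}. A relation including descendents of 1 was conjectured by A.~Oblomkov \cite[Conj.~5.2.1]{Obl}. Oblomkov, A.~Okounkov, and R.~Pandharipande conjectured that the normalized DT series are polynomials in the derivatives of $F_3(-q)$ over $\Q(q)$ \cite[\S4]{OOP}. Corollary \ref{F3} reduces this, on every 3-fold, to rationality for stable pairs. N.~Kuhn, H.~Liu, and F.~Thimm prove wall-crossing formulas when $K$ is trivial up to a torus character, with an explicit correspondence for descendent vertices in the Calabi-Yau limit \cite{KLT}. In higher rank, a Behrend weighted form of \eqref{GKeq} is proved in \cite{BR}, and the factor $M((-1)^rq)^{r\sfc}$ was known for the Quot schemes of a fixed vector bundle \cite{Miz}.
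\end{remark}

\begin{remark}
We do not prove that $\sZ_{\PT}(\tau)$ is rational for $r>1$, apart from the case of Corollary \ref{laurent}. We also do not treat strictly $\mu_H$-semistable sheaves.
\end{remark}

\subsection{Idea of proof and heuristics}
The standard way to cross a wall with virtual classes is to add a full flag, which breaks the wall into simple ones, and to localize on master spaces. This goes back to M.~Thaddeus \cite{Tha} and T.~Mochizuki \cite{Moc} and was developed by D.~Joyce \cite{Joy}. It requires a 2-term obstruction theory on the whole stack. This fails for $\fM_n$ on every 3-fold, since $\Ext^3(\O_x,\O_x)\neq0$. We proceed as follows.

\begin{enumerate}
\item The dual of $\Ext^3(E,E)_0$ is the space of traceless Higgs fields $\phi:E\to E\otimes K$. Pairs $(E,\phi)$ are objects on the Calabi-Yau 4-fold $\Tot K$, and their stack does carry a virtual class. It is of the type studied in \cite{KL,BJ,OT}, but we construct it directly and need no orientation theory. The price is that points can now run off to infinity along the fibres of $K$. Scaling the fibres does not preserve the volume form, so it cannot be used to localize.
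\item After adding a flag, one must insert the Euler class of the tangent bundle to the flag variety. Our main observation is that this class has a \emph{compactly supported} refinement. Projection onto the points far from the zero section is an endomorphism of $(E,\phi)$, and by stability it moves the flag. A partition of unity turns these projections into a vector field with compact zero locus (Lemma \ref{zeros}).
\item On a master space the zero locus is not compact, but all of its points near infinity are fixed by the circle action. We prove a localization formula for this situation (Lemma \ref{loc}). It shows that a simple wall with $k$ points contributes an explicit operator $\sL_k$ on $\DD$, times a sign and a number which does not depend on $r,L,\beta$ (Proposition \ref{simple}).
\item The $\sL_k$ commute, and averaging over random stability parameters sums all the walls to an exponential. The unknown numbers are then read off from the Hilbert scheme of points. Determining point contributions in this way is an idea used by A.~Bojko on Calabi-Yau 4-folds \cite{Boj}.
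\end{enumerate}

\section{Moduli spaces}\label{moduli}

From now on we fix $n_0$ and only consider $n\leq n_0$. For $E\in\fM_n$ we have $\cH^0(E)\in\DT_{n-\ell}$, where $\ell$ is the length of $\cH^1(E)$. Hence the sheaves $\cH^0(E)$ form a bounded family.

\subsection{Objects on the wall}

\begin{lemma}\label{framing}
Given a bounded family of non-zero torsion free sheaves $\F$, there is a vector bundle $G$ such that, for every member, $\mu_{\min}(G)>\mu_{\max}(\F)$ and $\Ext^i(G,\F)\neq0$ exactly for $i=1$.
\end{lemma}
\begin{proof}
Let $\O(1)$ be very ample, $U=H^0(\O(1))$, and $\mathcal K=\ker(U\otimes\O_X\to\O(1))$. A saturated slope 0 subsheaf of a trivial bundle is trivial and $H^0(\mathcal K)=0$, so $\mu_{\max}(\mathcal K)<0$. Put $G^*=(\Sym^a\mathcal K)(m)$, so that
$$
0\to G^*\to\Sym^aU\otimes\O(m)\to\Sym^{a-1}U\otimes\O(m+1)\to0 .
$$
For $m\gg0$ this gives $\Ext^{\geq2}(G,\F)=0$ for all $a>0$, and for $a\gg m$ it gives $\chi(G,\F)<0$. Tensor products of $\mu$-semistable sheaves are $\mu$-semistable, so $\mu_{\max}(\Sym^a\mathcal K)\leq a\mu_{\max}(\mathcal K)$. Thus the slope inequality holds for $a\gg m$, and it implies $\Hom(G,\F)=0$.
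\end{proof}

Fix such a $G$ for our family and let $g=\rk G$. The letter $Q$ always denotes a sheaf of finite length. If $E\in\fM_n$ or $E=Q[-1]$, then $R\Hom(G,E)$ is concentrated in degree 1, and $V(E):=\Ext^1(G,E)$ surjects onto $\Hom(G,\cH^1(E))$. On $\fM_n$ we obtain a vector bundle of rank $N_n>0$, with $N_n=N_{n-1}+g$.

Consider the abelian category of triples $A=(\cA,V,f:\cA\to G\otimes V)$, where $\cA$ is a coherent sheaf and $V$ is a vector space. Let $E(A)$ be the complex $f$ in degrees $0,1$. It comes with a natural map $\epsilon_A:V\to\Ext^1(G,E(A))$. Conversely, for $E\in\fM_n$ or $E=Q[-1]$, the cone of the evaluation map $G\otimes V(E)[-1]\to E$ is a sheaf. So $E=E(A)$ for a unique triple $A$ with $\epsilon_A$ invertible. We call these triples \emph{admissible}.

This correspondence works in families. It identifies $\fM_n$ with the triples of the given determinant and numerical class for which $\cA$ is torsion free, $\operatorname{coker}f$ has finite length, $\ker f$ is $\mu$-stable, and $\epsilon_A$ is invertible. These conditions are open.\footnote{Stability of $\ker f$ is constructible. Over a discrete valuation ring, the special fibre of the kernel has finite colength in the kernel of the special fibre, so stability passes to the generic fibre.} Hence $\fM_n$ is open in the derived stack of complexes with fixed determinant \cite{STV}, and we give it this derived structure. Its tangent complex $\TT=R\Hom(E,E)_0[1]$ has amplitude $[-1,2]$ by Serre duality, because $E$ and $E\otimes K$ lie in the heart obtained by tilting at sheaves of finite length. Parametrizing $\cA$ by a Quot scheme and choosing a basis of $V$ writes $\fM_n=[\bZ/\Gamma]$. Here $\Gamma$ is reductive, and $\bZ$ is open in a derived scheme which is affine over a Grassmannian, all equivariantly.

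\begin{proposition}\label{good}
The classical stack $\fM_n$ has a proper good moduli space. Maps $[\mathbb A^1/\C^*]\to\fM_n$ are given by weighted filtrations with admissible graded pieces, in which the piece of rank $r$ has weight $0$.
\end{proposition}
\begin{proof}
\textbf{Step 1:} Write $P$ for Hilbert polynomials, ordered by their values at large integers. For $E\in\fM_n$, the polynomial $p=(P_E+N_n/g)/r$ does not depend on $n$. The additive function
$$
\zeta(A)=P_{E(A)}+\frac{\dim V}{g}-\rk E(A)\cdot p
$$
vanishes on admissible triples. We claim: \emph{if $A$ is admissible and $A_1\subset A$, then $\zeta(A_1)\leq0$, and in case of equality $A_1$ and $A_2=A/A_1$ are admissible.}

Put $E=E(A)$ and $E_i=E(A_i)$. Then $\cH^0(E_1)\subset\cH^0(E)$, and $\cH^1(E_1)$ is a quotient of $G\otimes V_1$. By stability and the slope inequality for $G$, the polynomial $\zeta(A_1)$ is quadratic with negative leading coefficient, unless $\dim\cH^1(E_1)\leq1$ and one of the following holds.

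(a) $\cH^0(E_1)=0$. Then $\zeta(A_1)=\dim V_1/g-P_{\cH^1(E_1)}$, so we may assume $E_1=Q[-1]$. The map $\epsilon_{A_1}$ is injective, since its composition with $V(E_1)\to V(E)=V$ is the inclusion. Hence $\dim V_1\leq g\ell(Q)$, which says $\zeta(A_1)\leq0$. In case of equality $\epsilon_{A_1}$ is invertible. It follows that $\epsilon_{A_2}$ is invertible and $\Hom(G,E_2)=0$. So $\cH^0(E_2)$ has no subsheaf of finite length. As it contains $\cH^0(E)$ with finite colength, it is $\mu$-stable or zero.

(b) $\dim\cH^0(E)/\cH^0(E_1)\leq1$. Then $E_2$ has rank 0 and
$$
\zeta(A_2)=P_{\cH^0(E_2)}-\ell(\cH^1(E_2))+\dim V_2/g .
$$
The surjection $V\to\Hom(G,\cH^1(E_2))$ factors through $V_2$, so $\zeta(A_2)\geq0$. In case of equality $\cH^0(E_2)=0$ and $\epsilon_{A_2}$ is invertible. Then $\cH^0(E_1)=\cH^0(E)$, $\cH^1(E_1)\subset\cH^1(E)$, and $\epsilon_{A_1}$ is invertible. This proves the claim.

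\smallskip\noindent
\textbf{Step 2:} By the claim, a filtration of an admissible triple has admissible associated graded if and only if all its steps have $\zeta=0$, and then each graded piece is admissible. Fixing the determinant forces the piece of rank $r$ to have weight 0. This is the second assertion.

In characteristic 0, a finite type stack with affine diagonal has a separated good moduli space if and only if it is $\Theta$-reductive and S-complete \cite[Thm.~A]{AHH}. These two conditions ask that certain families extend over one missing point. They hold for the stacks of coherent sheaves and of vector spaces \cite[\S7]{AHH}. The stack of all triples with fixed determinant is affine over their product, so they hold for it too. We must check that the graded triple $A_0=\bigoplus_w A_0^w$ at the missing point is admissible.

For $\Theta$-reductivity, $A_0$ is the associated graded of a filtration of an admissible triple. Its steps have the same numerical classes as on the generic fibre, so they have $\zeta=0$. For S-completeness, $A_0$ is the associated graded of two opposite filtrations of two admissible triples. Hence $\zeta(A_0^{\geq w})\leq0$ and $\zeta(A_0^{<w})\leq0$, and both vanish since their sum does. In either case $A_0$ is admissible.

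\smallskip\noindent
\textbf{Step 3:} Each $E\in\fM_n$ specializes to some $\cH^0(E)\oplus\bigoplus_i\O_{x_i}[-1]$. So does the sheaf obtained from $\cH^0(E)$ by successively taking kernels of surjections to the $\O_{x_i}$. Thus the projective scheme $\DT_n$ surjects onto the good moduli space, which is therefore proper.
\end{proof}

Below, subobjects and quotients are always meant in the sense of admissible triples. The functor $V$ is exact on them.

\subsection{Higgs fields}
Let $\fM_n^\dagger$ be the classical stack of pairs $(E,\phi)$ with $E\in\fM_n$ and $\phi\in\Hom(E,E\otimes K)_0$. It is affine over $\fM_n$, so it has a good moduli space, which is a cone over that of $\fM_n$.

By (A2) and Serre duality, $\phi$ vanishes on $\cH^0(E)$. The object on $\Tot K$ defined by $(E,\phi)$ is therefore supported on the zero section together with finitely many \emph{spectral points}. Fix a Hermitian metric on $K$, and let $\varrho(E,\phi)$ be the largest norm of a point of the support. In a family, the support is proper over the base, and off the zero section we have a flat family of sheaves of finite length. So $\varrho$ is continuous, and it descends to the good moduli space. It is homogeneous of degree 1 in $\phi$. If $\varrho=0$, then $(E,\phi)$ specializes to $\cH^0(E)\oplus\bigoplus\O_{x_i}[-1]$ with zero Higgs field. Thus $\varrho$ vanishes only on the compact vertex of the cone, and so
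\begin{equation}\label{proper}
\varrho\ \text{ is a proper function on the good moduli space of }\fM^\dagger_n .
\end{equation}

Similarly, let $\fT_k$ be the derived stack of length $k$ sheaves $Q$ on $X$. Let $\fT^\dagger_k$ be the classical stack of pairs $(Q,\phi:Q\to Q\otimes K)$, that is, of length $k$ sheaves on $\Tot K$. The function $\varrho$ is proper on its good moduli space $\Sym^k(\Tot K)$.

\subsection{Flags and master spaces}\label{flags}
Let $N=N_n$ and let $\theta\in\R^N$ have distinct entries, which we arrange in decreasing order. We consider $(E,\phi)\in\fM_n^\dagger$ together with a full flag $V_\bullet$ in $V=V(E)$. For a subspace $V'\subset V$ put
$$
\theta(V')=\sum_i\theta_i\dim\frac{V'\cap V_i}{V'\cap V_{i-1}},\qquad\theta(V/V')=\theta(V)-\theta(V').
$$
The vector $\theta$ defines a relatively ample class on the flag bundle. By the Hilbert-Mumford criterion and Proposition \ref{good}, a flagged pair is GIT semistable if and only if
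\begin{itemize}
\item $\theta(V(Q[-1]))\leq0$ for every $\phi$-invariant subobject $Q[-1]$, and
\item $\theta(V(Q[-1]))\geq0$ for every $\phi$-invariant quotient $Q[-1]$.
\end{itemize}
Call $\theta$ \emph{generic} if no non-empty set of its entries has sum 0. Then semistable points are stable. Their automorphism groups are trivial, being finite and also connected (the units of an algebra modulo scalars). So they form an algebraic space $W_n(\theta)$, projective over the good moduli space of $\fM^\dagger_n$.

\begin{lemma}\label{ends}
If all $\theta_i<0$, then $W_n(\theta)$ is the flag bundle over $\DT_n$. If all $\theta_i>0$, it is the flag bundle over $\PT_n$. Moreover $\PT_n$ is proper and $\Ext^3(E,E)_0=0$ on $\PT_n$.
\end{lemma}
\begin{proof}
The quotient $\cH^1(E)[-1]$ and the subobjects $\Hom(\O_x[-1],E)\otimes\O_x[-1]$ are $\phi$-invariant. So in the two cases semistability means $E\in\DT_n$, respectively $E\in\PT_n$. Any $\phi$ factors through a map $\cH^1(E)[-1]\to E\otimes K$, which is zero in both cases. Properness follows from Proposition \ref{good}.
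\end{proof}

Next let $\theta\in\R^{gk}$ have distinct entries with sum 0, such that no smaller non-empty set of entries has sum 0. The same inequalities define a moduli space $R_k(\theta)$ of flagged pairs $(Q,\phi)$, projective over $\Sym^k(\Tot K)$. Here we remove the scalar automorphisms by trivializing the line $V_1$. Let $R_k^\circ(\theta)$ be the open subset where $\phi$ is invertible.

Now let $\theta\in\R^N$ lie on a \emph{simple wall}: there is exactly one non-empty $S\subset\{1,\dots,N\}$ with $\sum_{i\in S}\theta_i=0$. Let $\theta^\pm$ be nearby generic points at which this sum has sign $\pm$. If there are no strictly $\theta$-semistable points, then $W_n(\theta^+)=W_n(\theta^-)$. Otherwise $|S|=gk<N$ for some $k$. The closed strictly semistable points are then the direct sums $E'\oplus Q[-1]$ of flagged pairs parametrized by
$$
\FF=W_{n-k}(\theta_{S^c})\times R_k(\theta_S),
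$$
with the two flags interleaved according to $S$. They have automorphism group $\C^*$, and all other semistable points have trivial automorphism group.

Let $\Lambda$ and $\Lambda'$ be the lines $V_i/V_{i-1}$ for $i=\min S$ and $i=\min S^c$. The automorphism groups $\C^*$ act on $\Hom(\Lambda',\Lambda)$ with weight 1. The \emph{master space} $\MM$ \cite{Tha} is the GIT stable locus in the bundle $\PP(\Lambda\oplus\Lambda')$. It consists of $\theta$-semistable flagged pairs with an isomorphism $\Lambda'\cong\Lambda$, together with a copy of $W_n(\theta^+)$ and of $W_n(\theta^-)$ in the two boundary sections. It is projective over the good moduli space of $\fM_n^\dagger$. Scaling the isomorphism gives a $\C^*$-action with
$$
\MM^{\C^*}=W_n(\theta^+)\sqcup W_n(\theta^-)\sqcup\FF .
$$
We normalize it so that on $\FF$ the summand $Q$ has weight 1. Then $E'$ has weight 0, and the normal line to $W_n(\theta^\pm)$ has weight $\pm1$.

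\subsection{The spectral vector field}
For $\rho\in(0,1)$, let $O_\rho$ be the analytic open set on which no spectral point has norm $\rho$. These sets form an open cover. On $O_\rho$, the part of the pair supported at points of norm $>\rho$ is a direct summand. Projection onto it is a holomorphic endomorphism $\Pi_\rho$ of the pair, and hence of $V$.

On each of $W_n(\theta)$, $R_k(\theta)$, $\MM$, choose a smooth partition of unity $\chi_\rho$ subordinate to this cover. On $\MM$ take it invariant under $S^1\subset\C^*$. Let $T_{\fl}$ be the pullback of the relative tangent bundle of the flag bundle. The endomorphism $\sum_\rho\chi_\rho\Pi_\rho$ of $V$ induces a smooth section $h$ of $T_{\fl}$.

\begin{lemma}\label{zeros}
The zero locus $Z(h)$ has the following properties.
\begin{enumerate}
\item On $W_n(\theta)$ it lies in the compact set $\{\varrho\leq1\}$.
\item On $R_k(\theta)$ it lies in the union of $R_k^\circ(\theta)$ and the compact set $\{\varrho\leq1\}$.
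\item On $\MM$, every zero outside the compact set $\{\varrho\leq1\}$ lies in $\FF$. At such a zero, $\sum\chi_\rho\Pi_\rho$ is the projection onto $V(Q[-1])$, and each point of the support of $(Q,\phi_Q)$ has norm $>\varrho(E',\phi')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sets $\{\varrho\leq1\}$ are compact by \eqref{proper}. At a zero of $h$, the endomorphism $\sum\chi_\rho\Pi_\rho$ preserves the flag. The projectors $\Pi_\rho$ are nested, so each one with $\chi_\rho>0$ is a polynomial in this endomorphism. It is therefore an idempotent of the \emph{flagged} pair. Stable flagged pairs have no idempotents other than 0 and 1, and $\Pi_\rho\neq1$ in positive rank. This gives (1) and (2). In (3), all $\Pi_\rho$ with $\chi_\rho>0$ are non-zero, because $\rho<1<\varrho$. So the flagged pair splits, the point lies in $\FF$, and each such $\Pi_\rho$ is the projection onto $Q[-1]$.
\end{proof}

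\section{Virtual classes}\label{virtual}

For a section $\Psi$ of an oriented vector bundle $\cG$, we write $e(\cG,\Psi)$ for the Euler class with support in the zero locus of $\Psi$. Its cap product with a Borel-Moore class is a Borel-Moore class on that zero locus.

\subsection{Three-term obstruction theories}
Let $\bZ$ be a derived scheme with quasi-projective truncation $Z$ and tangent complex of amplitude $[0,2]$. Resolve this complex on $Z$ by vector bundles $T^0\to T^1\xrightarrow{\delta}T^2$. The intrinsic normal cone \cite{BF} gives a cone $C\subset\ker\delta\subset T^1$ of pure dimension $\rk T^0$. The truncation of the shifted cotangent bundle $T^*[-2]\bZ$ is
$$
Z^\dagger=\{\phi\in T^{2*}:\phi\circ\delta=0\}.
$$
On $C\times_ZT^{2*}$, the bundle $T^1$ has the tautological section $v$ and the cosection $\sigma=\phi\circ\delta$, with $\sigma(v)=0$. A Hermitian metric turns $\sigma$ into a section $\bar\sigma$ orthogonal to $v$. Hence $v+\bar\sigma$ vanishes exactly on $Z^\dagger$, and we define
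\begin{equation}\label{virdef}
[Z^\dagger]^{\vir}=(-1)^{\rk T^2}\,e(T^1,v+\bar\sigma)\cap[C\times_ZT^{2*}]\ \in H^{BM}_*(Z^\dagger).
\end{equation}
Its complex dimension is the rank of the tangent complex. This is a topological form of the cosection localized class of Y.-H.~Kiem and J.~Li \cite{KL}; compare \cite{CLL}.

\begin{lemma}\label{props}
The class \eqref{virdef} does not depend on the resolution. It commutes with products and with pullback along smooth maps. If the tangent complex has amplitude $[0,1]$, it is the usual virtual class.
\end{lemma}
\begin{proof}
Pullback along an affine bundle is bijective on Borel-Moore homology. So by Jouanolou's trick we may compare classes after pulling the resolutions back to an affine scheme. There, any two resolutions become isomorphic after adding complexes $P\xrightarrow{\mathrm{id}}P$ in degrees $(0,1)$ or $(1,2)$. The first kind adds a factor $P$ to the cone, which is cut out by its tautological section. The second adds a factor $P^*$, cut out by the conjugate of its tautological section. This contributes $(-1)^{\rk P}$, which cancels the change of sign in \eqref{virdef}.

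For a smooth map $f$ we may likewise use the resolution $T^0\oplus T_f\to T^1\to T^2$, whose cone is the pullback of $C$. The cone of a product is the product of the cones. For the last statement take $T^2=0$.
\end{proof}

Applying this to finite-dimensional approximations of Borel constructions, we obtain classes on our quotient stacks, in particular on $\fM^\dagger_n$ and $\fT^\dagger_k$, with the same properties. Smooth pullback gives $[W_n(\theta)]^{\vir}$ and $[R_k(\theta)]^{\vir}$. By Lemma \ref{zeros}(1), we may define a linear functional on $\DD$ by
\begin{equation}\label{Idef}
I_n(\theta)(\tau)=\int_{[W_n(\theta)]^{\vir}}\tau\cdot e(T_{\fl},h).
\end{equation}
It does not depend on the partition of unity, since these form a convex set. The flag variety has Euler characteristic $N_n!$, so Lemmas \ref{ends} and \ref{props} give
\begin{equation}\label{Iends}
\frac{I_n(\theta)}{N_n!}=\int_{[\DT_n]^{\vir}}\ \ \text{if all }\theta_i<0,\qquad
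\frac{I_n(\theta)}{N_n!}=\int_{[\PT_n]^{\vir}}\ \ \text{if all }\theta_i>0 .
\end{equation}

\subsection{A global chart}
We now cut out the master space inside a manifold, up to affine bundles. The use of Jouanolou's trick for such a purpose is borrowed from \cite{OT}. Superscripts $f$ and $m$ denote fixed and moving parts.

\begin{lemma}\label{chart}
There exist a smooth variety $Y$ with a $\C^*$-action, equivariant vector bundles $\cE,T^2$ on $Y$, an invariant section $s$ and cosection $\sigma$ of $\cE$ with $\sigma(s)=0$, and a tower of equivariant affine bundles $\pi:\widetilde\MM:=Z(s,\sigma)\to\MM$, with the following properties. Let $T_{\rel}$ be the relative tangent bundle of the smooth map $\widetilde\MM\to\fM_n^\dagger$, and let $a=(ds,d\sigma)$.
\begin{enumerate}
\item In equivariant $K$-theory, $T_Y-\cE=\TT+T_{\rel}+T^{2*}-T^2$ on $\widetilde\MM$.
\item The complex
$$
\KK=\big[\,T_{\rel}\xrightarrow{\ \iota\ }T_Y\xrightarrow{\ a\ }\cE\oplus\cE^*\xrightarrow{\ a^*\ }T_Y^*\xrightarrow{\ \iota^*\ }T_{\rel}^*\,\big]
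$$
in degrees $-1,\dots,3$ is equivariantly quasi-isomorphic to the cone of the map $[\,\cdot\,,\phi]:R\Hom(E,E)_0\to R\Hom(E,E\otimes K)_0$.
\item The class $(-1)^{\rk (T^2)^f}e(\cE^f,s+\bar\sigma)\cap[Y^f]$ is the pullback under $\pi$ of
$$
[W_n(\theta^+)]^{\vir}+[W_n(\theta^-)]^{\vir}+[W_{n-k}(\theta_{S^c})]^{\vir}\times[R_k(\theta_S)]^{\vir}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1:} Let $[\bZ/\Gamma]$ be the derived bundle $\PP(\Lambda\oplus\Lambda')$ over the flag bundle over $\fM_n$. Then $\MM$ is open in $[Z^\dagger/\Gamma]$. Everything in this step is equivariant for the reductive group $\Gamma\times\C^*$. After replacing $\bZ$ by a tower of affine bundles over it, we may assume that it is affine.\footnote{Over a projective variety, use the splittings of $H^0(\O(1))\otimes\O\to\O(1)$. Over an open subset $U$ of an affine derived scheme, use $\{(x,\psi)\in U\times\mathcal I:\psi(x)=1\}$, where $\mathcal I$ is a finite-dimensional invariant space of functions cutting out the complement.} Embed it in a smooth affine variety $B$. The relative cotangent complex is represented on $Z$ by vector bundles $T^{2*}\to T^{1*}$ in degrees $-2,-1$. These extend to $B$ once we multiply $B$ by suitable varieties of idempotent matrices. Attach cells as in \cite[Thm.~4.1]{BBJ}, using these projective modules in place of free ones. After shrinking $B$ to an affine neighbourhood of $Z$, this gives
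\begin{equation}\label{standard}
\bZ=\Spec\Sym_{\O_B}\big(T^{1*}[1]\oplus T^{2*}[2]\big),
\end{equation}
with differential given by a section $s$ of $T^1$ and a map $\delta:T^1\to T^2$ such that $\delta(s)=0$.

On $B^\dagger=\Tot T^{2*}$ put $\sigma=\phi\circ\delta$, so that $Z^\dagger=Z(s,\sigma)$. The graphs of $s/\lambda$ lie in $\ker\delta$ and form a flat family with limit $C$ as $\lambda\to0$. Throughout this family $v+\bar\sigma$ vanishes exactly on $Z^\dagger$. Hence
\begin{equation}\label{chartclass}
[Z^\dagger]^{\vir}=(-1)^{\rk T^2}e(T^1,s+\bar\sigma)\cap[B^\dagger].
\end{equation}

Choose an invariant open $U\subset B^\dagger$ which meets $Z^\dagger$ in the preimage of $\MM$, and an affine bundle $\widetilde U\to U$ with $\widetilde U$ affine. The group $\Gamma$ acts freely on the closed subset $Z(s,\sigma)\subset\widetilde U$, so the orbits in this subset are closed. Let $Y$ be the quotient of the open set of closed free orbits in $\widetilde U$, and let $\cE$ be the descent of $T^1$. Property (1) is immediate.

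\smallskip\noindent
\textbf{Step 2:} By \eqref{standard}, the tangent complex of $T^*[-2]\bZ$ is $T_{B^\dagger}\xrightarrow{a}T^1\oplus T^{1*}\xrightarrow{a^*}T^*_{B^\dagger}$. The smooth map $f:\bZ\to\fM_n$ gives the Lagrangian correspondence \cite{Cal}
$$
T^*[-2]\fM_n\longleftarrow\bZ\times_{\fM_n}T^*[-2]\fM_n\longrightarrow T^*[-2]\bZ,
$$
whose two maps have relative tangent complexes $T_f$ and $T_f^*[-3]$. So the tangent complex of $T^*[-2]\fM_n$ is obtained by adjoining $T_f$ in degree $-1$ and, dually, $T_f^*$ in degree 3. Passing to $\widetilde U$ and dividing by $\Gamma$ changes $T_f$ and $T_{B^\dagger}$ by the same bundles, and produces $\KK$. On the other hand, Serre duality identifies $T^*[-2]\fM_n$ with the derived stack of traceless Higgs pairs. Its tangent complex is the cone in (2).

\smallskip\noindent
\textbf{Step 3:} Each component of $Y^f$ comes from a lift $\C^*\to\Gamma\times\C^*$. It is obtained by applying Step 1 to the fixed parts of $B,T^1,T^2$ under this lift. These fixed parts present the derived fixed locus of $\bZ$ in the form \eqref{standard}. By \eqref{chartclass} and Lemma \ref{props}, the class in (3) is therefore the pullback of the class \eqref{virdef} attached to the derived fixed locus of $\PP(\Lambda\oplus\Lambda')$.

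For $W_n(\theta^\pm)$ this fixed locus is a boundary section, which is the derived flag bundle over $\fM_n$. For $\FF$ it is the derived stack of flagged objects $E'$ and $Q$, with isomorphisms $\Lambda'\cong\Lambda$ and $\det E'\otimes(\det Q)^{-1}\cong L$. The line bundle $\det Q$ is canonically trivial on the truncation. Since the $r$th power map of the derived Picard stack is \'etale, $\det Q$ has a canonical $r$th root. Twisting $E'$ by the inverse of this root changes neither the truncation nor the traceless Higgs fields. After this twist, and after twisting $Q$ by $\Lambda'^{-1}$, the stack becomes a product. One factor is the flag bundle over $\fM_{n-k}$, and the other is the flag bundle over $\fT_k$ with $V_1$ trivialized. Now (3) follows from Lemma \ref{props}.
\end{proof}

\subsection{Localization with fixed points at infinity}
Let $S^1$ act on an oriented manifold $Y$ and on an oriented real vector bundle $\cG$ over it. Let $\Psi$ be a smooth invariant section with zero locus $Z$. Along $Y^f$, the normal bundle $\cN$ and the bundle $\cG^m$ decompose uniquely into complex bundles $\cN_{|w|}$, $\cG_{|w|}$ of weights $w>0$. The complex orientations of these determine orientations of $Y^f$ and $\cG^f$, and hence a class $[Z^f]^{\vir}=e(\cG^f,\Psi)\cap[Y^f]$. Assume:
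\begin{equation}\label{hyp}
\begin{gathered}
\text{outside a compact subset of $Z$, every point of $Z$ is fixed}\\
\text{and $d\Psi:\cN\to\cG^m$ is an isomorphism.}
\end{gathered}
\end{equation}
The open and closed part of $Z^f$ on which $\rk\cN_{|w|}\neq\rk\cG_{|w|}$ for some $w$ is then compact. On the rest, $d\Psi$ defines classes $\kappa_w=\cG_{|w|}-\cN_{|w|}$ in $K$-theory with compact supports. With $t$ the equivariant parameter, we have there
\begin{equation}\label{ratio}
\frac{e(\cG^m)}{e(\cN)}=\prod_{w>0}\Big(1+\sum_{i>0}\frac{c_i(\kappa_w)}{(wt)^i}\Big).
\end{equation}
Using $c_i(\kappa_w)\in H^*_c$, we regard the coefficients of all negative powers of $t$ in this ratio as classes in $H^*_c(Z^f)$.

\begin{lemma}\label{loc}
Under assumption \eqref{hyp}, every $\alpha\in H^*_{S^1}(Z)$ satisfies
$$
\int_{[Z^f]^{\vir}}\Res_t\Big(\alpha\,\frac{e(\cG^m)}{e(\cN)}\Big)=0,
$$
where $\Res_t$ is the coefficient of $t^{-1}$.
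\end{lemma}
\begin{proof}
We adapt the usual cobordism argument \cite{Kal}. Remove from $Y$ an invariant open tubular neighbourhood of $Y^f$, identified with the unit disc bundle of $\cN$. What remains of $Z$ is compact, and $S^1$ acts on the complement with finite stabilizers. So the integral of $\alpha\cdot e(\cG,\Psi)$ over the boundary orbifold $S(\cN)/S^1$ is zero.

Deform the section on the boundary through
$$
(y,v)\mapsto\big(\Psi^f(y,\lambda v),\ \lambda^{-1}\Psi^m(y,\lambda v)\big),\qquad\lambda\in[0,1].
$$
At $\lambda=0$ this is $(\Psi^f(y),d\Psi_y(v))$. A zero with $\lambda>0$ is a non-fixed point of $Z$. A zero with $\lambda=0$ lies over a point of $Z^f$ where $d\Psi$ is not injective. So the zero locus of the homotopy is compact by \eqref{hyp}. It maps to $Z$ by $(y,\lambda v)$, so $\alpha$ extends over it. We conclude that
$$
\int_{[Z^f]^{\vir}}\mathrm{pr}_*\big(\alpha\cdot e(\cG^m,d\Psi(v))\big)=0,\qquad \mathrm{pr}:S(\cN)/S^1\to Z^f .
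$$

It remains to see that $\mathrm{pr}_*(t^j\,e(\cG^m,d\Psi(v)))=\Res_t\,t^je(\cG^m)/e(\cN)$ in $H^*_c$. Without supports, this is the standard formula for a weighted projective bundle. This settles the compact part of $Z^f$. Where the ranks agree, both sides are characteristic classes of the maps $\cN_{|w|}\to\cG_{|w|}$, relative to the locus where these are invertible. The universal pair is homotopy equivalent to $\mathbf B\times\mathbf B$ relative to the diagonal, where $\mathbf B=\prod_wBU(\rk\cN_{|w|})$. Restriction to the diagonal is surjective on cohomology. Hence relative cohomology injects into absolute cohomology, and the two sides agree.
\end{proof}

\section{Master space calculation}

Let $\Phi_k:\DD\to\DD[z]$ be the algebra map which is the identity on $\DD^+$ and on $\ch_i(1)$ for $i<3$, and which sends
$$
\ch_{i+3}(1)\longmapsto\ch_{i+3}(1)-k\,\frac{z^i}{i!}.
$$
It is the substitution $\ch(\mathbb E)\mapsto\ch(\mathbb E)-ke^z\pt$. Define $\sL_k:\DD\to\DD$ by $\sL_k\tau=\langle\Phi_k\tau\rangle$. Since $\Phi_k$ fixes each $\ch_j(\pt)$, the operators $\sL_k$ commute with each other.

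\begin{proposition}\label{simple}
There are numbers $b_k(\vartheta)$, depending only on $X$, $G$, and the chamber of the parameter $\vartheta$ of $R_k(\vartheta)$, such that at every simple wall with $|S|=gk$
$$
I_n(\theta^-)-I_n(\theta^+)=(-1)^{rk}\,b_k(\theta_S)\;I_{n-k}(\theta_{S^c})\circ\sL_k .
$$
Here $I_{n-k}=0$ if $\fM_{n-k}$ is empty.
\end{proposition}
\begin{proof}
We may assume $|S|<N_n$. Write $W'=W_{n-k}(\theta_{S^c})$ and $R=R_k(\theta_S)$.

\smallskip\noindent
\textbf{Step 1:} Take the chart of Lemma \ref{chart}. Choosing smooth invariant sections identifies $\pi:\widetilde\MM\to\MM$ with a smooth $S^1$-equivariant vector bundle. Let $\xi$ be the tautological section of its relative tangent bundle $T_\pi$. Extend $T_{\fl},T_\pi,h,\xi$ smoothly and equivariantly to an analytic neighbourhood of $\widetilde\MM$, which we still call $Y$. Put
$$
\cG=\cE\oplus T_{\fl}\oplus T_\pi,\qquad\Psi=(s+\bar\sigma,\ h,\ \xi).
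$$
Then $\pi$ identifies the zero locus $Z$ of $\Psi$ with $Z(h)\subset\MM$. Let $Z_\infty=Z\cap\{\varrho>1\}$. By Lemma \ref{zeros}(3), $Z_\infty$ has compact complement in $Z$ and is contained in $\FF$.

On $\FF$ the universal object is $E'\oplus Q\otimes\Lambda'[-1]$, with weights 0 and 1. By Lemma \ref{chart}(2), the weight $w$ part $\KK_w$ is acyclic for $w>1$, and
\begin{equation}\label{K1}
\KK_1[1]\cong\Lambda'\otimes\Cone\big(R\Hom(E',Q)\longrightarrow R\Hom(E',Q\otimes K)\big),
\end{equation}
where the map is $\psi\mapsto\phi_Q\psi-\psi\phi'$. Up to shift, this cone computes morphisms between the two objects on $\Tot K$. On $Z_\infty$ they have disjoint supports, so $\KK_1$ is acyclic there. Thus each $\KK_w$, $w>0$, has a class in the $K$-theory with compact supports of $Z\cap\FF$.

\smallskip\noindent
\textbf{Step 2:} We claim that \eqref{hyp} holds and that $\kappa_w=-[\KK_w]$ on $Z\cap\FF$.

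For a complex equivariant bundle $\mathcal U$, a Hermitian metric identifies $\mathcal U_{|w|}=\mathcal U_w\oplus\overline{\mathcal U_{-w}}$ with $(\mathcal U\oplus\mathcal U^*)_w$. Write $(\cdot)^{\mathrm{ad}}$ for Hermitian adjoints. The derivative of $s+\bar\sigma$ then becomes
$$
D=a+(a^*)^{\mathrm{ad}}:(T_Y\oplus T_Y^*)_w\longrightarrow(\cE\oplus\cE^*)_w .
$$
Rolling up the complex $\KK_w$, we see that $-[\KK_w]$ is represented by
$$
(D,\iota^{\mathrm{ad}}):\cN_{|w|}\longrightarrow\cE_{|w|}\oplus(T_{\rel})_{|w|}.
$$
On $Z_\infty$, exactness of $\KK_w$ says that $D$ is surjective and that $\iota$ identifies $(T_{\rel})_{|w|}$ with its kernel.

The bundle $T_{\rel}$ is filtered with graded pieces $T_\pi$, $T_{\PP^1}$, $T_{\fl}$, where $T_{\PP^1}$ is the relative tangent bundle of $\PP(\Lambda\oplus\Lambda')$. On $\FF$ the piece $T_{\PP^1}$ has weight 0. After a smooth splitting, $\kappa_w$ is therefore represented by the map $(D,d(h,\xi))$ between the same two bundles. On $Z_\infty$, the endomorphism $d(h,\xi)\circ\iota$ of $(T_{\rel})_{|w|}$ is triangular. It is the identity on $T_\pi$. On $T_{\fl}^m$ it is the linearization of the vector field on the flag variety induced by the projection onto $V(Q[-1])$, by Lemma \ref{zeros}(3).\footnote{Derivatives of the $\chi_\rho$ do not contribute. If $\chi_\rho>0$, the vector field of $\Pi_\rho$ vanishes at the point. If $\chi_\rho=0$, the point is a minimum of $\chi_\rho$.} So all its eigenvalues are $\pm1$. In particular it is invertible, which proves \eqref{hyp}.

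Moreover, a complex automorphism with non-zero real eigenvalues is homotopic to the identity: multiply it by $\sqrt{-1}$ and interpolate linearly. This applies to both $d(h,\xi)\circ\iota$ and $\iota^{\mathrm{ad}}\circ\iota$. A map of the form $(D,D')$ is invertible exactly when $D'\circ\iota$ is, and the maps $D'$ with given $D'\circ\iota$ form an affine space. Hence our two representatives are homotopic through isomorphisms over $Z_\infty$. This proves the claim.

\smallskip\noindent
\textbf{Step 3:} Apply Lemma \ref{loc} to $\alpha=\tau$. By Lemma \ref{chart}(1) and (3), up to the overall sign $(-1)^{\rk T^2}$, each fixed component of $\MM$ contributes its virtual class, capped with $e(T_{\fl}^f,h)$ and divided by $e((\TT+T_{\PP^1})^m)$. For $W_n(\theta^\pm)$ the residue is $\pm I_n(\theta^\pm)(\tau)$.

On $\FF$, the weight $\pm1$ parts of $\TT$ have ranks $\pm rk$. So $1/e(\TT^m)=(-1)^{rk}+O(t^{-1})$, which fixes the sign relative to \eqref{ratio}. Let $\kappa$ be the class of the cone in \eqref{K1}, so that $\kappa_1=\Lambda'\otimes\kappa$ and $\kappa_w=0$ for $w>1$. Substituting $z=t+c_1(\Lambda')$ does not change the residue. We obtain
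\begin{equation}\label{residue}
I_n(\theta^-)(\tau)-I_n(\theta^+)(\tau)=(-1)^{rk}\int_{[W']^{\vir}\times[R]^{\vir}}e(T^f_{\fl},h)\,\Res_z\Big(\tau\sum_{i>0}\frac{c_i(\kappa)}{z^i}\Big),
\end{equation}
where $\tau$ is evaluated on $\ch(E')-e^z\ch(Q)$.

\smallskip\noindent
\textbf{Step 4:} We separate the two factors. Replace $\phi'$ in \eqref{K1} by $\lambda\phi'$ and let $\lambda$ go from 1 to 0. By Lemma \ref{zeros}(3), the cone stays acyclic on $Z_\infty$. So we may take
$$
\kappa=R\Hom(E',\mathcal Q),\qquad\mathcal Q=\Cone(\phi_Q:Q\to Q\otimes K).
$$
This is a class on all of $W'\times R$, relative to $W'\times R^\circ$.

The bundle $T^f_{\fl}$ is the sum of the flag tangent bundles of $W'$ and $R$. In each of the two components of $h$, deform the partition of unity linearly to one pulled back from the corresponding factor. Parts (1) and (2) of Lemma \ref{zeros} hold throughout, so the zeros outside $W'\times R^\circ$ stay in a compact set. Hence \eqref{residue} is an integral over the product of $e(T_{\fl},h)\cap[W']^{\vir}$ and
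$$
\gamma=e(T_{\fl},h)\cap[R]^{\vir}.
$$
The stack $\fT_k$ has virtual dimension 0, and trivializing $V_1$ adds 1. So $\gamma$ has real dimension 2. In what follows, $\equiv$ means equality modulo K\"unneth components of degree $>2$ on $R$.

The complex $\mathcal Q\otimes K^{-1}$ is the derived restriction to the zero section of the universal sheaf on $\Tot K\times R$. The support $\Sigma$ of that sheaf is finite over $R$, and $\Tot K$ is a manifold of real dimension 8. Therefore $H^i_\Sigma(\Tot K\times R)=0$ for $i<8$.\footnote{If $f:\Sigma\to R$ is the projection, this group is $H^{i-8}(\Sigma,f^!\Q)$, and $f^!$ is left exact for finite $f$.} It follows that the localized Chern character \cite{Ive} of $\mathcal Q$, which lies in $H^*(X)\otimes H^*(R,R^\circ)$, vanishes in degrees $<8$. Since $H^*(X)$ stops in degree 6,
$$
\ch(\mathcal Q)\equiv\pt\otimes\omega\qquad\text{for some }\omega\in H^2(R,R^\circ).
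$$
Riemann-Roch with supports gives $\ch(\kappa)\equiv\omega\sum_j(-1)^j\ch_j(\pt)$, where $\ch_j(\pt)$ refers to $E'$. As $\omega^2\equiv0$,
$$
\sum_{i>0}\frac{c_i(\kappa)}{z^i}\equiv\sum_{j\geq0}\frac{(-1)^jj!\,\ch_{j+1}(\kappa)}{z^{j+1}}\equiv\omega\sum_{j\geq0}\frac{j!\,\ch_j(\pt)}{z^{j+1}} .
$$
The class $\omega$ uses up the dimension of $\gamma$. So in $\tau$ we may replace $\ch(Q)$ by its restriction $k\pt$ to a point of $R$, which turns $\tau$ into $\Phi_k\tau$. The residue in \eqref{residue} becomes $\omega\cdot\sL_k\tau$. The proposition follows with $b_k(\theta_S)=\int_\gamma\omega$. This number is defined by Lemma \ref{zeros}(2), and it involves only the space $R_k(\theta_S)$.
\end{proof}

\section{Averaging calculation}

We now sum over the simple walls. We extend $I_n(\theta)$ and $b_k(\theta)$ to unordered $\theta$ by symmetry. Both are constant on the chambers of finite hyperplane arrangements, so they take finitely many values.

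\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1:} Let $\eta\in\R^{N_n}$ have independent standard Gaussian entries. Write $\eta+y$ for the result of adding $y\in\R$ to each entry, and put
$$
J_n(y)=\frac{1}{N_n!}\,\mathbf E\big[I_n(\eta+y)\big].
$$
By \eqref{Iends}, $J_n(y)$ tends to $\int_{[\DT_n]^{\vir}}$ as $y\to-\infty$.

Almost surely, the line $y\mapsto\eta+y$ meets only simple walls. It meets the wall of $S$ at $y_S=-\frac1{|S|}\sum_{i\in S}\eta_i$. By \eqref{Iends} and Proposition \ref{simple},
$$
I_n(\eta+y)=N_n!\int_{[\PT_n]^{\vir}}+\sum_{k>0}\ \sum_{\substack{|S|=gk\\ y_S>y}}(-1)^{rk}\,b_k(\eta_S+y_S)\,I_{n-k}(\eta_{S^c}+y_S)\circ\sL_k .
$$
The number $y_S$ depends only on $\eta_S$, which is independent of $\eta_{S^c}$. So averaging over $\eta_{S^c}$ replaces $I_{n-k}(\eta_{S^c}+y_S)$ by $N_{n-k}!\,J_{n-k}(y_S)$. There are $N_n!/((gk)!\,N_{n-k}!)$ choices of $S$. Hence
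\begin{equation}\label{integral}
J_n(y)=\int_{[\PT_n]^{\vir}}+\sum_{k>0}(-1)^{rk}\int_y^\infty J_{n-k}(y')\circ\sL_k\ d\nu_k(y').
\end{equation}
Here $\nu_k$ is the pushforward under $y_S$ of $b_k(\eta_S+y_S)/(gk)!$ times Gaussian measure on $\R^{gk}$. It is a finite signed measure without atoms, and it depends only on $X$ and $G$. Let $a_k=\nu_k(\R)$.

Iterating \eqref{integral} terminates, because $\fM_n$ is empty for $n\ll0$. In the limit $y\to-\infty$, the product $\sL_{k_m}\cdots\sL_{k_1}$ occurs with weight $(\nu_{k_1}\times\dots\times\nu_{k_m})\{y_1<\dots<y_m\}$. The operators commute, so we may symmetrize this weight, which gives $a_{k_1}\cdots a_{k_m}/m!$. Thus for all $\tau\in\DD$
\begin{equation}\label{expform}
\sZ_{\DT}(\tau)=\sZ_{\PT}\Big(\exp\Big(\sum_{k>0}a_k\,((-1)^rq)^k\,\sL_k\Big)\tau\Big)\mod q^{n_0+1}.
\end{equation}

\smallskip\noindent
\textbf{Step 2:} Only the $a_k$ with $k\leq k_0$ matter in \eqref{expform}, where $k_0$ is the difference between $n_0$ and the smallest $n$ with $\fM_n\neq\varnothing$. In Lemma \ref{framing}, choose $G$ so that it also works for $\O_X$ and the ideal sheaves of at most $k_0$ points. Then \eqref{expform} holds modulo $q^{k_0+1}$, with the \emph{same} numbers $a_k$, for $(r,L,\beta)=(1,\O_X,0)$.

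In that case $\DT_n=\Hilb^n(X)$, and the only PT stable object is $\O_X$. J.~Li \cite{Li} and M.~Levine and Pandharipande \cite{LP} proved that
$$
\sum_nq^n\deg[\Hilb^n(X)]^{\vir}=M(-q)^{\sfc}
$$
for every smooth projective 3-fold. Taking $\tau=1$, we find that $a_k$ is the coefficient of $q^k$ in $\sfc\log M(q)$ for $k\leq k_0$. Since $n_0$ was arbitrary, \eqref{expform} holds to all orders with these values.

\smallskip\noindent
\textbf{Step 3:} For $\tau\in\DD^+$ we have $\Phi_k(\tau e^{\mathsf U})=\tau e^{\mathsf U}e^{-ku(z)}$. So $\sL_k$ acts on $\DD^+[\![u_0,u_1,\dots]\!]\,e^{\mathsf U}$ as multiplication by $\langle e^{-ku(z)}\rangle$. The exponential in \eqref{expform} therefore acts as multiplication by
$$
\exp\big\langle\,\sfc\log M\big((-1)^rq\,e^{-u(z)}\big)\big\rangle ,
$$
which gives \eqref{maineq}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{stationary} and \ref{F3}]
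The first is the case $u=0$, since $\ch_0(\pt)=r$. For the second, differentiate \eqref{maineq} $m$ times in the variables $u_i$ and set $u=0$. A derivative of order $j+1$ of $\log M((-1)^rqe^{-u(z)})$ at $u=0$ is a monomial in $z$ times $(q\frac d{dq})^jF_3((-1)^rq)$. In rank 1, the PT descendent series are rational for toric 3-folds \cite{PP} and for Fano 3-folds \cite{KM,AJ}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{laurent}]
It suffices to show that $\PT_n$ is empty for $n\gg0$. Let $E\in\PT_n$, with $\F=\cH^0(E)$ and $Q=\cH^1(E)$. If $\F^{**}/\F$ were non-zero, it would give a non-zero map $\O_x[-1]\to\F\to E$. So $\F$ is reflexive. The $\mu$-stable reflexive sheaves with fixed $r,c_1,c_2$ form a bounded family \cite[proof of Thm.~1.3]{GK2}. By Serre duality, the PT condition says $\ext^2(E,\O_X)=0$. Hence $\ext^1(\F,\O_X)$ surjects onto $\ext^3(Q,\O_X)$. The first of these sheaves has bounded finite length. So the length of $Q$ is bounded, and therefore so is $n$.
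\end{proof}

\end{document}
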